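\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{note}[thm]{Note}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\F}{\mathcal{F}}
\DeclareMathOperator{\pb}{pb}
\DeclareMathOperator{\Sim}{sim}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Real}{Re}

\begin{document}

\title[Polynomially bounded matrices]
{Similarity constants of polynomially bounded matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $T$ be an $n\times n$ matrix such that $\|f(T)\|\le M\|f\|_\infty$
for all polynomials $f$. J.~Bourgain proved in 1986 that $T$ is turned
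into a contraction by a similarity with condition number
$O(M^4\log n)$. G.~Pisier's solution of the Halmos problem showed that a
condition number of order $\sqrt{\log n}$ may be necessary. We prove
that the correct exponent of $\log n$ is $1$, for every $M>1$. More
precisely, we construct nilpotent matrices which require a condition
number of at least $c(M)^{\log^*n}\log n$, where $\log^*n$ is the number
of logarithms needed to bring $n$ down to $1$. Hence Bourgain's estimate
cannot be improved by a factor $\log\log n$, nor by any further iterate
of the logarithm. The construction rests on linear pencils of matrices
which are multiples of coisometries on the torus.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Estimates which hold when commuting quantities are substituted into an
operator expression may fail for non-commuting ones, and similarity to a
contraction depends on the latter. A small example appears in the work
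of D.~S.~Kalyuzhny\u{\i}-Verbovetzki\u{\i} \cite{KV} on multivariable
$\rho$-contractions. There a tuple of operators is studied through its
linear pencil $z_1A_1+\cdots+z_NA_N$, and pencils with unitary values on
the torus serve as models. A nilpotent $3\times3$ pencil passes all tests
by commuting contractions, while a product of two of its values has
spectral radius greater than one. This rules out simultaneous similarity
to a contractive pencil. On the other hand, control of all
non-commutative words gives such a similarity, by a theorem of
V.~I.~Paulsen.

For one operator, the corresponding question is the problem of
P.~R.~Halmos \cite{Ha}: is every polynomially bounded operator similar to
a contraction? In finite dimensions the answer is yes, and one asks for
the size of the similarity. Let $\sigma(n,M)$ be the supremum of the
condition numbers needed for $n\times n$ matrices with polynomial bound
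at most $M$. For $M>1$ and $n\ge2$,
\begin{equation}\label{eq:known}
 c(M)\sqrt{\log n}\le\sigma(n,M)\le CM^4\log n .
\end{equation}
The upper estimate is due to J.~Bourgain \cite{Bo}. The lower one was
obtained by G.~Pisier \cite{Pi} along with his negative solution of the
Halmos problem; for other treatments of his example see \cite{DP,Ki}.
These results leave open which power of $\log n$ is the right one, and we
know of no later improvement of either order of growth. Bounds
independent of $n$ are available under positivity assumptions. This is
the case for $\rho$-contractions \cite{OA,HM}, and in the recent work on
the complete Crouzeix inequality \cite{OAI,PT}. Such assumptions are
stronger than polynomial boundedness.

Our aim is to determine the exponent. We prove that, for $1<M\le2$ and
$n\ge2$,
\begin{equation}\label{eq:main}
 \sigma(n,M)\ge\Bigl(\frac{M-1}{400}\Bigr)^{2\log^*n+1}\log n .
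\end{equation}
Thus the exponent is $1$. We do not find the exact order of
$\sigma(n,M)$, but the ratio of Bourgain's bound to \eqref{eq:main} grows
more slowly than every iterate $\log\cdots\log n$.

Like the nilpotent pencil in \cite{KV}, our
operator looks small to commutative tests and large to non-commutative
ones. From \cite{Pi} we take the use of analytic martingales. The
triangular form of our operator goes back to S.~R.~Foguel \cite{Fo} and
V.~V.~Peller \cite{Pe}. In Pisier's example the two diagonal entries are
a shift and a backward shift on a Hardy space. The main new point here is
to let them act on spaces with matrix weights. Each weight is a large
multiple of a projection of small trace, yet on any vector chosen in
advance its quadratic form is, on average, almost that of the identity.

Section~\ref{sec:prelim} contains the definitions, the known results, a
reduction to finite dimensions, and the facts on martingales that we
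need. In Section~\ref{sec:pencils} we build embeddings of matrix algebras
from linear pencils and compose them along a tree. In
Section~\ref{sec:operator} these embeddings are used to define an
operator, which is shown to be polynomially bounded. In
Section~\ref{sec:similar} we evaluate a matrix polynomial at this
operator and deduce \eqref{eq:main}.

\section{Preliminaries}\label{sec:prelim}

Logarithms are taken to base $2$, and $\log^*n$ is the least $j$ for
which the $j$-th iterate $\log^{(j)}n$ is at most $1$. We write $\D$ for
the open unit disk and $\T$ for the unit circle, with normalized Lebesgue
measure $d\zeta$. The algebra of complex $k\times k$ matrices, with the
operator norm, is $\M_k$. Its normalized trace is denoted by $\tau$,
whatever the value of $k$. Inner products are linear in the first
argument.

For an $\M_k$-valued polynomial $F=[F_{\alpha\beta}]$ and a bounded
operator $T$ on a Hilbert space $\mathcal H$, set
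$\|F\|_\infty=\sup_{\D}\|F(z)\|$, and let $F(T)=[F_{\alpha\beta}(T)]$ act
on $\mathcal H^k$. The \emph{polynomial bound} and the \emph{similarity
constant} of $T$ are
\begin{align*}
 \pb(T)&=\sup\{\|f(T)\|: f\text{ a scalar polynomial},\
 \|f\|_\infty\le1\},\\
 \Sim(T)&=\inf\{\|S\|\|S^{-1}\|:\|STS^{-1}\|\le1\}.
\end{align*}
Both are at least $1$. The quantity to be estimated is
\[
 \sigma(n,M)=\sup\{\Sim(T):T\in\M_n,\ \pb(T)\le M\}.
\]

\begin{thm}\label{thm:known}
\begin{enumerate}
\item[(i)] $\Sim(T)$ is the supremum of $\|F(T)\|$ over matrix
polynomials $F$ of all sizes with $\|F\|_\infty\le1$.
\item[(ii)] There is an absolute constant $C$ such that
$\sigma(n,M)\le CM^4\log n$ for all $n\ge2$ and $M\ge1$.
\end{enumerate}
\end{thm}

Part (i) is Paulsen's theorem \cite{Pa}. We need only its easy half,
$\|F(T)\|\le\Sim(T)\|F\|_\infty$, which follows from the existence of a
unitary dilation of a contraction. Part (ii) is the theorem of Bourgain
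\cite{Bo}; it enters only in Corollary~\ref{cor:exponent}.

The next lemma allows us to work in an infinite-dimensional space,
provided that we control the size and the degree of $F$.

\begin{lem}\label{lem:finite}
Let $\pb(T)\le2$, and let $F$ be an $\M_k$-valued polynomial of degree at
most $d$, where $d\ge1$, with $\|F\|_\infty\le1$. For every $n\ge4kd^2$
there is a nilpotent $T'\in\M_n$ with $\pb(T')\le\pb(T)$ and
$\Sim(T')\ge\frac12\|F(T)\|$.
\end{lem}

\begin{proof}
Let $S$ be the nilpotent shift on $\C^m$, $m=4d^2$, and let $U$ be a
unitary dilation of $S$. For a scalar polynomial $f$, the spectral
theorem gives
\[
 \|f(T\otimes S)\|\le\|f(T\otimes U)\|
 \le\sup_{\lambda\in\T}\|f(\lambda T)\|\le\pb(T)\|f\|_\infty .
\]
Choose unit vectors $x=(x_\alpha)$ and $y=(y_\alpha)$ in $\mathcal H^k$
with $|\langle F(T)x,y\rangle|\ge\|F(T)\|-\frac12$. For
$e=m^{-1/2}(1,\ldots,1)$ one has $\langle S^\nu e,e\rangle=1-\nu/m$ when
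$0\le\nu\le m$. The coefficients of $F$ have norm at most $1$, and
$\|T^\nu\|\le2$. Hence
\[
 |\langle F(T\otimes S)(x\otimes e),y\otimes e\rangle
 -\langle F(T)x,y\rangle|\le2\sum_{\nu=1}^d\frac{\nu}{m}\le\frac12 .
\]
Restrict $T\otimes S$ to the invariant subspace generated by the $k$
vectors $x_\alpha\otimes e$, whose dimension is at most $km$. Adding a
zero direct summand, we get a nilpotent $T'\in\M_n$ with
$\pb(T')\le\pb(T)$ and $\|F(T')\|\ge\|F(T)\|-1$. Thus
$\|F(T)\|\le\Sim(T')+1\le2\Sim(T')$.
\end{proof}

Let $0=\rho_0<\rho_1<\cdots<\rho_K<1$. Define a Markov chain as follows:
$Z_0=0$, and $Z_t$ is distributed on the circle $|z|=\rho_t$ according to
harmonic measure at $Z_{t-1}$. Let $\F_t$ be the $\sigma$-algebra
generated by $Z_0,\ldots,Z_t$, and $\E_t$ the corresponding conditional
expectation. If $x$ is a polynomial in $z$, or in $\bar z$, with scalar,
vector or matrix coefficients, then
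\[
 x_t:=x(Z_t),\qquad 0\le t\le K,
\]
is a martingale. We shall often use the orthogonality of martingale
increments in the following form. If $(h_t)_{s\le t\le b}$ is a bounded
martingale with values in a Hilbert space and
$s\le a_1\le b_1\le a_2\le b_2\le\cdots\le b$, then
\begin{equation}\label{eq:orth}
 \|h_s\|^2+\sum_\nu\E_s\|h_{b_\nu}-h_{a_\nu}\|^2\le\E_s\|h_b\|^2 .
\end{equation}
For $t\ge1$ write $Z_t=\rho_t\xi_t$ with $\xi_t\in\T$, and let
$\vartheta_{s,t}\in[0,\pi]$ be the arc distance between $\xi_s$ and
$\xi_t$.

\begin{lem}\label{lem:chain}
\begin{enumerate}
\item[(i)] If $m\in\mathbb N$ and $(\rho_{t-1}/\rho_t)^m\le\frac12$, then
the conditional law of $\xi_t^m$ given $\F_{t-1}$ has density at most $3$
with respect to $d\zeta$.
\item[(ii)] If $1\le s<t$ and $L>0$, then
$\E\min\{2,L\vartheta_{s,t}\}\le\sqrt{8\pi L(1-\rho_s)}$.
\end{enumerate}
\end{lem}

\begin{proof}
For $s<t$ and $\nu\ge1$ we have $\E_s\xi_t^{m\nu}=(Z_s/\rho_t)^{m\nu}$.
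So the conditional law of $\xi_t^m$ given $\F_s$ is harmonic measure on
$\T$ at $(Z_s/\rho_t)^m$. This gives (i). It also shows that the argument
$\theta\in[-\pi,\pi]$ of $\xi_t/\xi_s$ has density
\[
 \frac1{2\pi}\,\frac{1-\rho^2}{(1-\rho)^2+4\rho\sin^2(\theta/2)}
 \le\frac1{2\pi}\,\frac{1-\rho^2}{(1+\rho)^2\sin^2(\theta/2)}
 \le\frac{\pi(1-\rho)}{2\theta^2},
\]
where $\rho=\rho_s/\rho_t\ge\rho_s$. Hence $\vartheta_{s,t}>\varepsilon$
with probability at most $\pi(1-\rho_s)/\varepsilon$. The expectation in
(ii) is therefore at most $L\varepsilon+2\pi(1-\rho_s)/\varepsilon$, and
we minimize over $\varepsilon>0$.
\end{proof}

\section{Linear pencils and embeddings of matrix algebras}
\label{sec:pencils}

In what follows, $*$-homomorphisms are not assumed to be unital. The
first lemma gives embeddings of $\M_k$ into small corners of $\M_r$ with
the property that any fixed functional on $\M_r$ restricts, on average,
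almost to a multiple of the trace. Statements of this kind are called
decoupling theorems in quantum information theory; see, e.g.,
\cite{HHWY}. We need a version with one parameter on the circle and with
polynomial bounds. Its proof uses the quadratic exponentials familiar
from \cite{Al,WF}.

\begin{lem}\label{lem:embed}
Let $k,R,p$ be positive integers with $kR\le p$ and $p\ge2$. There exist
an integer $r$ with $kR\le r\le p^7$ and $*$-homomorphisms
$\pi_\zeta:\M_k\to\M_r$, $\zeta\in\T$, such that:
\begin{enumerate}
\item[(i)] for each $B$, the function $\zeta\mapsto\pi_\zeta(B)$ is a
trigonometric polynomial of degree at most $p^{22}$;
\item[(ii)] $\tau(\pi_\zeta(B))=\tau(B)/R$;
\item[(iii)] for every linear functional $\omega$ on $\M_r$,
\[
 \Bigl(\int_\T\|R\,\omega\circ\pi_\zeta-\omega(I)\tau\|^2\,
 d\zeta\Bigr)^{1/2}\le\frac{\|\omega\|}{p},
\]
where the norms are those of the dual spaces of $\M_k$ and $\M_r$.
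\end{enumerate}
\end{lem}

\begin{proof}
Choose a prime $q$ with $2p^4<q<4p^4$, and put $r=kRq\le4p^5\le p^7$.
Write $a\in\{0,\ldots,r-1\}$ as $a=\mu q+\gamma$ with $0\le\mu<kR$ and
$0\le\gamma<q$. For $0\le\alpha<k$ define a unit vector
$\psi_{\alpha,a}\in\C^q$ by
\[
 \psi_{\alpha,a}(s)=q^{-1/2}\exp\Bigl(2\pi\sqrt{-1}\,
 \Bigl[\frac{\alpha\mu}{k}
 +\frac{(\mu+\alpha kR)s^2+\gamma s}{q}\Bigr]\Bigr),\qquad 0\le s<q.
\]
Since $k^2R<q$, the residue of $\mu+\alpha kR$ modulo $q$ determines
$(\alpha,\mu)$. Two of these vectors with different $(\alpha,\mu)$ have
inner product of modulus $q^{-1/2}$, by the formula for a quadratic Gauss
sum. Two with the same $(\alpha,\mu)$ and different $\gamma$ are
orthogonal. Thus
\begin{equation}\label{eq:coherence}
 |\langle\psi_{\beta,b},\psi_{\alpha,a}\rangle|\le q^{-1/2},
 \qquad(\alpha,a)\ne(\beta,b).
\end{equation}
Summing first over $\gamma$ and then over $\mu$, we also find
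\begin{equation}\label{eq:tight}
 \sum_a\psi_{\alpha,a}\psi_{\beta,a}^*=kR\,\delta_{\alpha\beta}I .
\end{equation}

Let $(e_a)$ be the standard basis of $\C^r$. By \eqref{eq:tight}, each of
the linear pencils $\sum_az_a\psi_{\alpha,a}e_a^*$ is a multiple of a
coisometry at every point of $\T^r$. We restrict these pencils to a
curve. Put $n_a=a+2ra^2\le2r^3\le p^{22}$. For $a\ne b$, the difference
$n_b-n_a$ is nonzero and determines $(a,b)$. Indeed, its residue modulo
$2r$ determines $b-a$, and then $b^2-a^2$ determines $a+b$. Set
\[
 V_\alpha(\zeta)=\sum_a\zeta^{n_a}\psi_{\alpha,a}e_a^*,\qquad
 \pi_\zeta(B)=\frac1{kR}\sum_{\alpha,\beta}B_{\alpha\beta}
 V_\alpha(\zeta)^*V_\beta(\zeta).
\]
We have $V_\alpha V_\beta^*=kR\,\delta_{\alpha\beta}I$. Hence $\pi_\zeta$
is a $*$-homomorphism, and
$\tr(V_\alpha^*V_\beta)=r\delta_{\alpha\beta}$, which gives (ii).
Property (i) is clear.

For (iii), put $E_{\alpha\beta}=V_\alpha^*V_\beta-\delta_{\alpha\beta}I$.
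Then
\[
 R\pi_\zeta(B)-\tau(B)I
 =\frac1k\sum_{\alpha,\beta}B_{\alpha\beta}E_{\alpha\beta}(\zeta),
\]
so the norm under the integral in (iii) is at most
$\frac1k\sum_{\alpha,\beta}|\omega(E_{\alpha\beta}(\zeta))|$. Fix
$\alpha,\beta$. By \eqref{eq:coherence}, the $(a,b)$ entry of
$E_{\alpha\beta}(\zeta)$ is $c_{ab}\zeta^{n_b-n_a}$ with
$|c_{ab}|\le q^{-1/2}$. Write $\omega(C)=\sum C_{ab}w_{ba}$, where the
matrix $[w_{ab}]$ has trace norm $\|\omega\|$. Parseval's identity yields
\[
 \int_\T|\omega(E_{\alpha\beta}(\zeta))|^2d\zeta
 =\Bigl|\sum_ac_{aa}w_{aa}\Bigr|^2+\sum_{a\ne b}|c_{ab}w_{ba}|^2
 \le\frac{2\|\omega\|^2}{q}\le\frac{\|\omega\|^2}{p^4}.
\]
By the triangle inequality, the left-hand side of (iii) is at most
$kp^{-2}\|\omega\|\le\|\omega\|/p$.
\end{proof}

From now until the end of the proof of Theorem~\ref{thm:test}, fix
$j\ge1$ and integers $N_1,\ldots,N_j$ such that
\begin{equation}\label{eq:N}
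 1\le N_i\le2^{\Lambda_{i-1}},\qquad\text{where }\Lambda_0=1,\quad
 \Lambda_i=N_1\cdots N_i .
\end{equation}
Put $k_0=2$. For $i=1,\ldots,j$ in turn, set
\[
 R_i=2^{i+1}N_i,\qquad p_i=2^{i+1}k_{i-1}\Lambda_i ,
\]
take the $*$-homomorphisms $\pi^{(i)}_\zeta:\M_{k_{i-1}}\to\M_{r_i}$
which Lemma~\ref{lem:embed} provides for $(k_{i-1},R_i,p_i)$, and put
$k_i=r_i^{N_i}$. We identify $\M_{k_i}$ with $\M_{r_i}^{\otimes N_i}$ and
write $k=k_j$. Observe that
\begin{equation}\label{eq:params}
 R_1\cdots R_i\le k_i,\qquad p_i\ge2^{i+2}N_i\ge8 .
\end{equation}

Consider the ordered rooted tree in which the root $o$ has \emph{level}
$j$, and a vertex of level $i\ge1$ has $N_i$ children, of level $i-1$.
The vertices of level $0$ are the \emph{leaves}. We write $|v|$ for the
distance from $v$ to the root, and $u\prec v$ if $u$ is a proper ancestor
of $v$. A vertex of level $i$ has at most $\Lambda_i$ descendants on any
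given level. There are $\Lambda_j$ leaves in all.

Number the vertices by $t(v)\in\{0,\ldots,K\}$ in depth-first order: a
vertex comes first, and is followed by the subtrees of its children, one
after another. Thus $t(o)=0$. Put
\[
 a(v)=t(v)-1,\qquad b(v)=\max\{t(w):v\preceq w\}.
\]
The intervals $[a(w),b(w)]$ of the children $w$ of $u$ are consecutive
and fill $[t(u),b(u)]$. For a leaf, $b(v)=t(v)$. If $v$ is a child of a
vertex of level $i$, and $t=t(v)$, set
\[
 p(t)=p_i,\qquad D_t=p_i^{22}.
\]

Let $\zeta=(\zeta_1,\ldots,\zeta_K)\in\T^K$. Suppose that $u$ has level
$i\ge1$ and children $w_1,\ldots,w_{N_i}$, and let
$Q_l=\pi^{(i)}_{\zeta_{t(w_l)}}(I)$. For $w=w_l$ define two
$*$-homomorphisms $\M_{k_{i-1}}\to\M_{k_i}$ by
\begin{align*}
 \pi_w(B)&=I^{\otimes(l-1)}\otimes\pi^{(i)}_{\zeta_{t(w)}}(B)
 \otimes I^{\otimes(N_i-l)},\\
 \widetilde\pi_w(B)&=(I-Q_1)\otimes\cdots\otimes(I-Q_{l-1})\otimes
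 \pi^{(i)}_{\zeta_{t(w)}}(B)\otimes I^{\otimes(N_i-l)}.
\end{align*}
Starting from $\Pi_o=\widetilde\Pi_o=\mathrm{id}_{\M_k}$, define
recursively
\[
 \Pi_w=R_i\,\Pi_u\circ\pi_w,\qquad
 \widetilde\Pi_w=\widetilde\Pi_u\circ\widetilde\pi_w .
\]
Each $\Pi_v$ is a positive multiple of a $*$-homomorphism into $\M_k$. It
preserves $\tau$ and depends only on the $\zeta_s$ with $s\le t(v)$. For
$h,h'\in\C^k$ put
\[
 \langle h,h'\rangle_v=\langle\Pi_v(I)h,h'\rangle,\qquad
 \|h\|_v=\langle h,h\rangle_v^{1/2}.
\]
Then
\begin{equation}\label{eq:CS}
 |\langle\Pi_v(B)h,h'\rangle|\le\|B\|\,\|h\|_v\|h'\|_v .
\end{equation}
Finally, let $J=\mathrm{diag}(1,-1)\in\M_{k_0}$, and for a leaf $v$ let
$U_v=\widetilde\Pi_v(J)$.

\begin{prop}\label{prop:U}
\begin{enumerate}
\item[(i)] For each $\zeta\in\T^K$, the linear pencil
$\sum_v\lambda_vU_v$, where $v$ runs over the leaves, is contractive
whenever all $|\lambda_v|\le1$.
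\item[(ii)] $\tau(\Pi_v(J)U_v)\ge\frac12$ and $\tau(|\Pi_v(J)|)=1$.
\item[(iii)] $U_v$ is a trigonometric polynomial in the variables
$\zeta_s$, $s\le t(v)$, of degree at most $D_s$ in $\zeta_s$. For each
$i$, at most $N_i$ of the variables on which it depends belong to
vertices of level $i-1$.
\end{enumerate}
\end{prop}

\begin{proof}
If $w\ne w'$ are siblings, then
$\widetilde\pi_w(B)\widetilde\pi_{w'}(B')=0$, as one sees in the tensor
factor of the earlier sibling. So the $U_v$ are self-adjoint contractions
with $U_vU_{v'}=0$ for $v\ne v'$. This gives (i).

For $w=w_l$ as above,
$R_i\tau(\pi_w(B)\widetilde\pi_w(B'))=(1-1/R_i)^{l-1}\tau(BB')$. Applying
this along the path to $v$, and using $J^2=I$, we get
\[
 \tau(\Pi_v(J)U_v)\ge\prod_{i=1}^j(1-1/R_i)^{N_i}
 \ge1-\sum_{i=1}^j2^{-i-1}\ge\frac12 .
\]
Also $|\Pi_v(J)|=\Pi_v(I)$. This proves (ii).

The variables of $U_v$ are those of the non-root vertices $w\preceq v$
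and of their earlier siblings. Each occurs in just one tensor factor of
one of the maps $\widetilde\pi_w$, so (iii) follows from
Lemma~\ref{lem:embed}(i).
\end{proof}

\begin{note}
The pencil in (i) is a counterpart of the pencils $U\sum_kz_kP_k$ of
\cite[Section~3]{KV}, in which $U$ is unitary and the $P_k$ are mutually
orthogonal projections.
\end{note}

Define integers $m_1<\cdots<m_{K+1}$ by
\begin{equation}\label{eq:m}
 m_1=1,\qquad m_{t+1}=p(t)^{30}m_t .
\end{equation}

\begin{lem}\label{lem:size}
$\log(4km_{K+1}^2)\le10^{j+2}\Lambda_j$.
\end{lem}

\begin{proof}
We claim that $\log p_i\le10^i\Lambda_{i-1}$. For $i=1$ this holds since
$p_1\le16$. If it holds for $i$, then
$\log k_i\le7N_i\log p_i\le7\cdot10^i\Lambda_i$. For $i<j$, \eqref{eq:N}
gives $\log\Lambda_{i+1}\le2\Lambda_i$, and so
\[
 \log p_{i+1}\le i+2+7\cdot10^i\Lambda_i+2\Lambda_i
 \le10^{i+1}\Lambda_i .
\]
This proves the claim, and also $\log k\le7\cdot10^j\Lambda_j$. There are
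$\Lambda_j/\Lambda_{i-1}$ vertices of level $i-1$. Therefore
\[
 \log m_{K+1}=30\sum_{i=1}^j\frac{\Lambda_j}{\Lambda_{i-1}}\log p_i
 \le34\cdot10^j\Lambda_j ,
\]
and the assertion follows.
\end{proof}

\section{A polynomially bounded operator}\label{sec:operator}

Take the Markov chain of Section~\ref{sec:prelim} with
\begin{equation}\label{eq:rho}
 \rho_t=\exp(-4/m_{t+1}),\qquad 1\le t\le K,
\end{equation}
and from now on let $\zeta_t=\xi_t^{m_t}$. Then $\Pi_v$ and
$\|\cdot\|_v$ become random and $\F_{t(v)}$-measurable. Since
$(\rho_{t-1}/\rho_t)^{m_t}\le\exp(-3)$, Lemma~\ref{lem:chain}(i) applies
to each $\zeta_t$.

\begin{lem}\label{lem:key}
Let $u$ have level $i\ge1$, let $w$ be a child of $u$, and let
$w\preceq v$. Let $h,h'$ be bounded $\F_{a(w)}$-measurable random vectors
in $\C^k$, and let $B$ be a contraction in the domain of $\Pi_v$. Then
\[
 \Bigl(\E_{a(w)}\bigl|\langle\Pi_v(B)h,h'\rangle
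 -\tau(B)\langle h,h'\rangle_u\bigr|^2\Bigr)^{1/2}
 \le\frac{\|h\|_u\|h'\|_u}{\Lambda_i}.
\]
\end{lem}

\begin{proof}
Suppose that $w$ is the $l$-th child of $u$. The functional
\[
 \omega(C)=\langle\Pi_u(I^{\otimes(l-1)}\otimes C\otimes
 I^{\otimes(N_i-l)})h,h'\rangle,\qquad C\in\M_{r_i},
\]
is $\F_{a(w)}$-measurable, because $t(u)\le a(w)$. We have
$\omega(I)=\langle h,h'\rangle_u$ and, by \eqref{eq:CS},
$\|\omega\|\le\|h\|_u\|h'\|_u$. Next, $\Pi_v(B)=\Pi_w(B')$ for a random
matrix $B'$ with $\tau(B')=\tau(B)$ and
$\|B'\|\le R_1\cdots R_{i-1}\le k_{i-1}$. Hence, pointwise,
\[
 |\langle\Pi_v(B)h,h'\rangle-\tau(B)\langle h,h'\rangle_u|
 \le k_{i-1}\bigl\|R_i\,\omega\circ\pi^{(i)}_{\zeta_{t(w)}}
 -\omega(I)\tau\bigr\| .
\]
Given $\F_{a(w)}$, the variable $\zeta_{t(w)}$ has density at most $3$.
By Lemma~\ref{lem:embed}(iii), the conditional $L^2$-norm of the
right-hand side is at most
$\sqrt3\,k_{i-1}\|\omega\|/p_i\le\|\omega\|/\Lambda_i$.
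\end{proof}

Let $f$ be a scalar polynomial with $|f|\le1$ on $\D$, and let $x$ be a
$\C^k$-valued polynomial. We assume that both are polynomials in $z$, or
both in $\bar z$. Then $(f_t)$, $(x_t)$ and $(f_tx_t)$ are martingales.
All our sequences are extended by the value $0$ at $t=-1$. For a vertex
$v$ and for $0\le g\le j$, put
\begin{gather*}
 \Delta_vx=x_{b(v)}-x_{a(v)},\\
 d_v(x)^2=\E\|\Delta_vx\|_v^2,\qquad
 c_v(x)^2=\E\,|\Delta_vf|^2\|x_{a(v)}\|_v^2,\\
 \mathbf d_g(x)^2=\sum_{|v|=g}d_v(x)^2,\qquad
 \mathbf c_g(x)^2=\sum_{|v|=g}c_v(x)^2 .
\end{gather*}
In particular, $\mathbf d_0(x)^2=\E\|x_K\|^2$ and $\mathbf c_0(x)=0$. The
dependence of $c_v$ and $\mathbf c_g$ on $f$ is not shown; they do not
change if $f$ is replaced by $\bar f$.

If $w$ is a child of $u$, write $x^w=x_{a(w)}-x_{a(u)}$. This vector is
$\F_{a(w)}$-measurable, and
\begin{equation}\label{eq:tele}
 x_{a(v)}=\sum_{o\prec w\preceq v}x^w .
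\end{equation}

\begin{lem}\label{lem:local}
Let $u$ be a vertex which is not a leaf. Then
\begin{equation}\label{eq:local}
 \max_w\E\|x^w\|_u^2\le d_u(x)^2,\qquad
 \sum_w\E\,|\Delta_wf|^2\|x^w\|_u^2\le4d_u(x)^2,
\end{equation}
where $w$ runs over the children of $u$.
\end{lem}

\begin{proof}
For $t(u)\le s\le b(u)$ let $h_s=\Pi_u(I)^{1/2}(x_s-x_{a(u)})$. On this
interval both $(h_s)$ and $(f_sh_s)$ are martingales, and their last
terms have $L^2$-norm at most $d_u(x)$. Since
$\|x^w\|_u=\|h_{a(w)}\|$, the first inequality follows. For the second,
write
\[
 (\Delta_wf)\,h_{a(w)}
 =(f_{b(w)}h_{b(w)}-f_{a(w)}h_{a(w)})-f_{b(w)}(h_{b(w)}-h_{a(w)}),
\]
and use the triangle inequality together with \eqref{eq:orth} for each of
the two martingales.
\end{proof}

\begin{prop}\label{prop:carleson}
For $0\le g\le j$,
\begin{align}
 \mathbf c_g(x)&\le3\sum_{g'<g}\mathbf d_{g'}(x),\label{eq:carleson}\\
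 \mathbf d_g(fx)&\le\mathbf d_g(x)+3\sum_{g'<g}\mathbf d_{g'}(x).
 \label{eq:mult}
\end{align}
\end{prop}

\begin{proof}
Fix a vertex $u$ with $|u|<g$, and let $i$ be its level. Let $v$ run over
the descendants of $u$ with $|v|=g$, and let $w=w(v)$ be the child of $u$
with $w\preceq v$. We have $|\Delta_vf|\le2$. So Lemma~\ref{lem:key},
with $B=I$ and $h=h'=x^w$, gives
\[
 \E\,|\Delta_vf|^2\|x^w\|_v^2
 \le\E\,|\Delta_vf|^2\|x^w\|_u^2+\frac4{\Lambda_i}\E\|x^w\|_u^2 .
\]
For a fixed $w$, the intervals $[a(v),b(v)]$ lie in $[a(w),b(w)]$ and do
not overlap. By \eqref{eq:orth}, the sum of the corresponding
$\E_{a(w)}|\Delta_vf|^2$ is at most $\E_{a(w)}|\Delta_wf|^2$. Moreover,
$\|x^w\|_u$ is $\F_{a(w)}$-measurable, and there are at most $\Lambda_i$
vertices $v$ altogether. Hence, by \eqref{eq:local},
\[
 \sum_v\E\,|\Delta_vf|^2\|x^{w(v)}\|_v^2\le8d_u(x)^2 .
\]
Sum this over the vertices $u$ with $|u|=g'$. By \eqref{eq:tele} and the
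triangle inequality,
$\mathbf c_g(x)\le\sqrt8\sum_{g'<g}\mathbf d_{g'}(x)$, which proves
\eqref{eq:carleson}. Now \eqref{eq:mult} follows from the identity
$\Delta_v(fx)=f_{b(v)}\Delta_vx+(\Delta_vf)x_{a(v)}$.
\end{proof}

\begin{note}
It is essential here that $f$ is scalar. The proof relies on the
factorization $\|(\Delta_vf)h\|_v=|\Delta_vf|\,\|h\|_v$, whose second
factor is then handled by Lemma~\ref{lem:key}.
\end{note}

For a leaf $v$, with $t=t(v)$, set
\[
 G_v=\zeta_t^{-2D_t}\Pi_v(J).
\]

\begin{prop}\label{prop:bilinear}
Let $f$ and $x$ be polynomials in $z$ as above, and let $y$ be a
$\C^k$-valued polynomial in $\bar z$. Then
\[
 \sum_{|v|=j}\E\,|\Delta_vf|\,|\langle G_vx_{a(v)},y_{b(v)}\rangle|
 \le8\Bigl(\sum_{g=0}^j\mathbf d_g(x)\Bigr)
 \Bigl(\sum_{g=0}^j\mathbf d_g(y)\Bigr).
\]
\end{prop}

\begin{proof}
For $u\prec v$, let $w$ again denote the child of $u$ with $w\preceq v$.
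Telescoping along the path to a leaf $v$, we obtain
\begin{multline}\label{eq:expand}
 \langle G_vx_{a(v)},y_{b(v)}\rangle
 =\langle G_vx_{a(v)},\Delta_vy\rangle\\
 +\sum_{u\prec v}\bigl(\langle G_vx^w,y^w\rangle
 +\langle G_vx_{a(u)},y^w\rangle+\langle G_vx^w,y_{a(u)}\rangle\bigr).
\end{multline}
By \eqref{eq:CS}, the first term contributes at most $c_v(x)d_v(y)$.

Now fix $u\prec v$, of level $i$. Since $\tau(J)=0$, Lemma~\ref{lem:key}
and the conditional Cauchy--Schwarz inequality show that
\begin{equation}\label{eq:one}
 \E\,|\Delta_vf|\,|\langle G_vh,h'\rangle|
 \le\frac1{\Lambda_i}\,\E\Bigl[(\E_{a(w)}|\Delta_vf|^2)^{1/2}
 \|h\|_u\|h'\|_u\Bigr]
\end{equation}
for bounded $\F_{a(w)}$-measurable $h,h'$. Apply \eqref{eq:orth} to the
martingale $f_s-f_{a(u)}$, $t(u)\le s\le b(u)$. It gives
$\E_{t(u)}|\Delta_vf|^2\le\E_{t(u)}|\Delta_uf|^2$, and hence
\[
 \E\,|\Delta_vf|^2\|x_{a(u)}\|_u^2\le c_u(x)^2 .
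\]
The same holds for $y$. Insert the three pairs $(h,h')$ from
\eqref{eq:expand} into \eqref{eq:one}. Use $|\Delta_vf|\le2$ for the
first pair, the last display for the other two, and the first inequality
in \eqref{eq:local} for all three. By the Cauchy--Schwarz inequality,
their total contribution is at most
\[
 \frac1{\Lambda_i}\bigl(2d_u(x)d_u(y)+c_u(x)d_u(y)+d_u(x)c_u(y)\bigr).
\]
There are $\Lambda_i$ leaves below $u$. Consequently, the sum to be
estimated does not exceed
\[
 \sum_{g=0}^j\bigl(2\mathbf d_g(x)\mathbf d_g(y)
 +\mathbf c_g(x)\mathbf d_g(y)+\mathbf d_g(x)\mathbf c_g(y)\bigr).
\]
It remains to apply \eqref{eq:carleson} to the pairs $(f,x)$ and
$(\bar f,y)$.
\end{proof}

Fix $0<\delta\le\frac14$. Let $\mathcal X$ (resp., $\mathcal Y$) be the
completion of the space of $\C^k$-valued polynomials in $z$ (resp., in
$\bar z$) in the Hilbert norm
\[
 \|x\|=\Bigl(\sum_{g=0}^j\delta^{2g}\mathbf d_g(x)^2\Bigr)^{1/2}.
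\]
The norm of a constant polynomial is its Euclidean norm. By
\eqref{eq:mult} and Young's inequality for convolutions of sequences,
\begin{equation}\label{eq:diag}
 \|fx\|\le\Bigl(1+\frac{3\delta}{1-\delta}\Bigr)\|x\|
 \le(1+4\delta)\|x\|
\end{equation}
in either space. Let $X$ be multiplication by $z$ on $\mathcal X$, and
$Y$ multiplication by $\bar z$ on $\mathcal Y$. Define
$W:\mathcal X\to\mathcal Y$ by
\[
 \langle Wx,y\rangle=\sum_{|v|=j}\E\langle G_vx_{a(v)},y_{b(v)}\rangle .
\]
This operator is bounded, since the sum is finite, $\|G_v\|\le k$, and
$\E\|x_t\|^2\le\mathbf d_0(x)^2$ for all $t$ (likewise for $y$). On
$\mathcal Y\oplus\mathcal X$ define
\begin{equation}\label{eq:T}
 T=\begin{bmatrix}Y^*&\delta^{2j+1}(Y^*W-WX)\\0&X\end{bmatrix}.
\end{equation}

\begin{thm}\label{thm:pb}
$\pb(T)\le1+13\delta$.
\end{thm}

\begin{proof}
Let $f$ be a scalar polynomial in $z$ with $\|f\|_\infty\le1$. Then
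\[
 f(T)=\begin{bmatrix}f(Y^*)&\delta^{2j+1}\Gamma(f)\\0&f(X)\end{bmatrix},
 \qquad\Gamma(f)=f(Y^*)W-Wf(X).
\]
The operator $f(Y^*)$ is the adjoint of multiplication by $\bar f$. So by
\eqref{eq:diag} both diagonal entries have norm at most $1+4\delta$, and
\begin{equation}\label{eq:Gamma}
 \langle\Gamma(f)x,y\rangle
 =\sum_{|v|=j}\E\,(\Delta_vf)\langle G_vx_{a(v)},y_{b(v)}\rangle .
\end{equation}
We have $\sum_g\mathbf d_g(x)\le\delta^{-j}(1-\delta^2)^{-1/2}\|x\|$, and
similarly for $y$. Thus Proposition~\ref{prop:bilinear} gives
$\|\Gamma(f)\|\le9\delta^{-2j}$, and
$\|f(T)\|\le1+4\delta+9\delta$.
\end{proof}

\section{On similarity of polynomially bounded matrices to contractions}
\label{sec:similar}

We now turn the pencil of Proposition~\ref{prop:U}(i) into a polynomial
in one variable. For a leaf $v$, with $t=t(v)$, define
\begin{gather*}
 \Phi_v(\eta)=\eta_t^{2D_t}U_v(\eta),\qquad\eta\in\T^K,\\
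 F_v(z)=\Phi_v(z^{m_1},\ldots,z^{m_K}),\qquad z\in\T .
\end{gather*}
By \eqref{eq:m} and induction, $\sum_{s<t}D_sm_s\le m_t$. Hence, by
Proposition~\ref{prop:U}(iii), all exponents of $z$ in $F_v$ lie between
$m_t$ and
\[
 \nu_t:=4D_tm_t=4p(t)^{-8}m_{t+1}.
\]
So $F_v$ extends to a polynomial in $z$, with $\|F_v\|_\infty\le1$. Put
\[
 F=\sum_{|v|=j}F_v .
\]
This is an $\M_k$-valued polynomial of degree at most $m_{K+1}$. By
Proposition~\ref{prop:U}(i) and the maximum principle,
$\|F\|_\infty\le1$.

\begin{lem}\label{lem:approx}
For every leaf $v$, $\ \E\|\Delta_vF-\Phi_v(\zeta)\|\le\frac14$.
\end{lem}

\begin{proof}
Let $t=t(v)$, so that $\Delta_vF=F(Z_t)-F(Z_{t-1})$. Since
$1-\rho_s\le4/m_{s+1}$, Lemma~\ref{lem:chain}(ii) gives
\begin{equation}\label{eq:angle}
 \E\min\{2,L\vartheta_{s,t}\}\le11\sqrt{L/m_{s+1}},\qquad1\le s<t .
\end{equation}
With $w$ running over leaves, write
$\Delta_vF-\Phi_v(\zeta)=A_1+A_2+A_3+A_4$, where
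\begin{align*}
 A_1&=\sum_{t(w)>t}F_w(Z_t)-\sum_{t(w)\ge t}F_w(Z_{t-1}),&
 A_3&=F_v(Z_t)-F_v(\xi_t),\\
 A_2&=\sum_{t(w)<t}\bigl(F_w(Z_t)-F_w(Z_{t-1})\bigr),&
 A_4&=F_v(\xi_t)-\Phi_v(\zeta).
\end{align*}

By the Schwarz lemma, $\|F_w(z)\|\le|z|^{m_{t(w)}}$. The ratios
$m_s/m_{t+1}$, $s>t$, are distinct positive integers, and so are the
ratios $m_s/m_t$, $s\ge t$. Therefore, by \eqref{eq:rho},
\[
 \|A_1\|\le2\sum_{\mu=1}^\infty\exp(-4\mu)<0.04 .
\]

Let $s=t(w)<t$. By Bernstein's inequality, $F_w$ has Lipschitz constant
at most $\nu_s$ on the closed disk. Also
$|Z_t-Z_{t-1}|\le4/m_t+\vartheta_{t-1,t}$. So \eqref{eq:angle} yields
\[
 \E\|F_w(Z_t)-F_w(Z_{t-1})\|\le4\nu_s/m_t+11\sqrt{\nu_s/m_t}
 \le15\sqrt{\nu_s/m_t}.
\]
Here $\nu_s/m_t\le4\cdot8^{-8}\cdot4^{-(t-1-s)}$, by \eqref{eq:params}
and \eqref{eq:m}. Summing over $s$, we get
$\E\|A_2\|\le60\cdot8^{-4}<0.02$. The same Lipschitz bound for $F_v$
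gives
\[
 \|A_3\|\le4\nu_t/m_{t+1}\le16\cdot8^{-8}<0.01 .
\]

Finally, $F_v(\xi_t)$ and $\Phi_v(\zeta)$ are the values of $\Phi_v$ at
the points $(\xi_t^{m_s})_s$ and $(\xi_s^{m_s})_s$. These points have the
same $t$-th coordinate, and $\Phi_v$ does not depend on the later ones.
Change the earlier coordinates one at a time. By Bernstein's inequality,
changing the $s$-th one alters $\Phi_v$ by at most
$\min\{2,D_sm_s\vartheta_{s,t}\}$. By \eqref{eq:angle}, this has
expectation at most $11p(s)^{-4}$. Proposition~\ref{prop:U}(iii) and
\eqref{eq:params} now give
\[
 \E\|A_4\|\le11\sum_{i=1}^jN_ip_i^{-4}
 \le11\cdot8^{-3}\sum_{i=1}^j2^{-i-2}<0.01 .
\]
The four bounds add up to less than $\frac14$.
\end{proof}

\begin{thm}\label{thm:test}
Let $N_1,\ldots,N_j$ satisfy \eqref{eq:N}, let $0<\delta\le\frac1{13}$,
and let $\log n\ge10^{j+2}\Lambda_j$. Then there exists a nilpotent
$T'\in\M_n$ such that
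\[
 \pb(T')\le1+13\delta,\qquad\Sim(T')\ge\tfrac18\,\delta^{2j+1}\Lambda_j .
\]
\end{thm}

\begin{proof}
Let $T$ be the operator \eqref{eq:T}. Regard the standard basis vectors
$e_\alpha$ of $\C^k$ as constant polynomials. Then
\[
 \mathbf x=k^{-1/2}(0\oplus e_\alpha)_\alpha,\qquad
 \mathbf y=k^{-1/2}(e_\alpha\oplus0)_\alpha
\]
are unit vectors in $(\mathcal Y\oplus\mathcal X)^k$. For the transposed
polynomial $F^\top$, formula \eqref{eq:Gamma} gives
\[
 \langle F^\top(T)\mathbf x,\mathbf y\rangle
 =\frac{\delta^{2j+1}}k\sum_{\alpha,\beta}
 \langle\Gamma(F_{\alpha\beta})e_\alpha,e_\beta\rangle
 =\delta^{2j+1}\sum_{|v|=j}\E\,\tau(G_v\Delta_vF).
\]
By Proposition~\ref{prop:U}(ii),
$\tau(G_v\Phi_v(\zeta))=\tau(\Pi_v(J)U_v)\ge\frac12$, and
$|\tau(G_vC)|\le\|C\|$ for all $C\in\M_k$. So Lemma~\ref{lem:approx}
shows that $\Real\E\,\tau(G_v\Delta_vF)\ge\frac14$ for each of the
$\Lambda_j$ leaves. Hence
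\[
 \|F^\top(T)\|\ge\tfrac14\,\delta^{2j+1}\Lambda_j,
 \qquad\text{while }\|F^\top\|_\infty\le1 .
\]
By Theorem~\ref{thm:pb}, $\pb(T)\le1+13\delta\le2$. By
Lemma~\ref{lem:size}, $n\ge4km_{K+1}^2$. Now apply Lemma~\ref{lem:finite}
to $T$ and $F^\top$.
\end{proof}

\begin{thm}\label{thm:main}
For every $n\ge2$ and $1<M\le2$ there exists a nilpotent $n\times n$
matrix $T$ such that $\pb(T)\le M$ and
\[
 \Sim(T)\ge\Bigl(\frac{M-1}{400}\Bigr)^{2\log^*n+1}\log n .
\]
\end{thm}

\begin{proof}
Put $j=\log^*n\ge1$, $\delta=(M-1)/13$ and $L=10^{-j-2}\log n$. Since
$16\cdot13^{2j+1}10^{j+2}\le400^{2j+1}$, it suffices to achieve
$\Sim(T)\ge\delta^{2j+1}L/16$. If $L<1$, then $T=0$ will do. If $L\ge1$,
define successively
\[
 N_i=\min\{2^{\Lambda_{i-1}},\lfloor L/\Lambda_{i-1}\rfloor\},
 \qquad i=1,\ldots,j .
\]
Then $\Lambda_i\le L$ for all $i$, and \eqref{eq:N} holds. Suppose that
$N_i=2^{\Lambda_{i-1}}$ for every $i$. Then $\Lambda_j$ is at least a
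tower of $j$ twos, so $\Lambda_j\ge n>L$, which is impossible. Hence
$N_i=\lfloor L/\Lambda_{i-1}\rfloor$ for some $i$, and
$\Lambda_j\ge\Lambda_i\ge L/2$. The assertion now follows from
Theorem~\ref{thm:test}.
\end{proof}

\begin{note}
Compare Theorem~\ref{thm:main} with the two sides of \eqref{eq:known}.
\end{note}

\begin{cor}\label{cor:exponent}
For every $M>1$ and every positive integer $m$,
\[
 \frac{\log n}{\log^{(m)}n}\le\sigma(n,M)\le CM^4\log n
\]
for all sufficiently large $n$. In particular,
\[
 \lim_{n\to\infty}\frac{\log\sigma(n,M)}{\log\log n}=1 .
\]
\end{cor}

\begin{proof}
The upper bound is Theorem~\ref{thm:known}(ii). For the lower bound we
may assume $M\le2$, since $\sigma(n,M)$ is non-decreasing in $M$. Let
$y=\log^{(m)}n$. For large $n$ one has $\log^*n=m+\log^*y=o(\log y)$. So
the factor in front of $\log n$ in Theorem~\ref{thm:main} is
$y^{-o(1)}$.
\end{proof}

\begin{rem}
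The restriction $M>1$ is necessary, because $\sigma(n,1)=1$. The factor
which separates Theorem~\ref{thm:main} from Bourgain's estimate has two
sources: each level of the tree costs a constant in Lemma~\ref{lem:size},
and a factor $\delta^2$ in Theorem~\ref{thm:pb}. We do not know whether
$\sigma(n,M)/\log n$ tends to zero for a fixed $M>1$.
\end{rem}

\end{document}
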